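\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\dif{\partial}
\def\ep{\varepsilon}
\def\tg{\tilde\gamma}
\def\lr#1{\langle{#1}\rangle}

\title[Effective hyperbolicity in arbitrary multiplicity]{Effective hyperbolicity for operators with characteristics of arbitrary multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the analytic hyperbolic symbols, of any multiplicity, for which the uniform Ivrii--Petkov conditions imply well posedness in every Gevrey class $s>2$. They are those whose limit localizations all have a transversal propagation cone. Up to triple characteristics the same condition is necessary and sufficient in $C^\infty$. Sufficiency requires neither analyticity nor any regularity of the multiple set. It yields the strong hyperbolicity, conjectured by Nishitani, of transversally strictly hyperbolic systems with transversal cone.
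\end{abstract}

\maketitle

\section{Introduction}

When the characteristics of a hyperbolic operator are at most double, one knows exactly when the lower order terms are irrelevant. The Cauchy problem is $C^\infty$ well posed for all of them if and only if the operator is effectively hyperbolic. Necessity is due to Ivrii and Petkov \cite{IP}, sufficiency to Iwasaki \cite{Iw} and Nishitani \cite{N1}. At a characteristic of order $k\geq3$ the lower order terms cannot be arbitrary, since the term of degree $m-j$ must vanish to order $k-2j$ \cite{IP}. (Operators which are hyperbolic only on one side of the initial surface are an exception, see \cite{N5}. We do not consider them.) The corresponding problem is to find the principal symbols for which the Ivrii--Petkov conditions are the only ones needed.

The answer has been expected to involve the propagation cone. Write $X=(x,\xi)\in\R^{2n+2}$, $\sigma((x,\xi),(y,\eta))=\xi\cdot y-x\cdot\eta$ and $\theta=(0;1,0,\dots,0)$. For a homogeneous polynomial $q(X)$, hyperbolic with respect to $\theta$, let $\Gamma(q)$ be the component of $\theta$ in $\{q\ne0\}$. Let $\Lambda(q)$ be the space of directions along which $q$ is constant, and put
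\[
C(q)=\{X\mid \sigma(X,Y)\le0\ \text{for all }Y\in\Gamma(q)\}.
\]
We call $q$ \emph{transversal} if $C(q)\cap\Lambda(q)=\{0\}$. At a double point $\rho$ of the principal symbol $p$, effective hyperbolicity means that the localization $p_\rho$ is transversal \cite{Ho}.

In higher multiplicity, well posedness was proved in \cite{N2} when the multiple set is a manifold, $p_\rho$ is strictly hyperbolic modulo its tangent space, and a strengthened form of transversality holds. More general sufficient conditions, based on smooth time functions, are given in \cite{KWN} and \cite{KWY}. Arbitrary lower order terms are treated in Gevrey classes in \cite{N3}. In the other direction, Bernardi and Nishitani \cite{BN} conjectured that the Ivrii--Petkov conditions never suffice when $p_\rho$ is not transversal, and they confirmed this for a third order model.

In this paper we give a necessary and sufficient condition. It cannot be the transversality of all the $p_\rho$, which turns out not to be sufficient even for triple characteristics in two variables (Section \ref{sec:ex}). One has to localize at moving points as well.

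We consider, in an open set $\Omega\subset\R^{n+1}$ with coordinates $x=(x_0,x')$, the operator $P=\sum_{j=0}^mP_{m-j}(x,D)$, $m\ge2$. Here $P_{m-j}$ is homogeneous of degree $m-j$ with $C^\infty$ coefficients, and
\[
p=P_m=\prod_{j=1}^mg_j,\qquad g_j=\xi_0-\lambda_j(x,\xi'),\qquad \lambda_1\ge\dots\ge\lambda_m\ \text{real}.
\]
Let $d_1(X)\le\dots\le d_m(X)$ be the numbers $|g_j(X)|$ in increasing order. We take the Ivrii--Petkov conditions in their uniform form (compare \cite{KWN}):
\begin{equation}\tag{IP}
|P_{m-j}|\le C\,d_{2j+1}\cdots d_m,\qquad |\xi|=1,\quad 1\le j<m/2,
\end{equation}
locally in $x$. This is no condition if the characteristics are at most double. If they are at most triple and $d_3$ is comparable to the distance from the triple set, it just says that $P_{m-1}$ vanishes on that set.

A \emph{limit localization} of $p$ at $\rho\in T^*\Omega\setminus0$ is a homogeneous polynomial $q\neq0$ which is a locally uniform limit
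\[
q(Z)=\lim_{\nu\to\infty}c_\nu\,p(X_\nu+r_\nu Z),\qquad X_\nu\to\rho,\quad r_\nu\to+0,\quad c_\nu\in\R .
\]
Constant $X_\nu$ gives $p_\rho$. Limit objects of this kind are familiar from the theory of maximal hypoellipticity \cite{HN}. We introduce two conditions on $p$.

\begin{itemize}
\item[(T)] Every limit localization of degree at least $2$ is transversal.
\item[(T$^+$)] No limit localization $q$ has a multiple zero in $C(q)\setminus\{0\}$.
\end{itemize}

Clearly (T$^+$) implies (T). They are equivalent if the characteristics are at most triple (Lemma \ref{lem:cone}). For double characteristics both reduce to effective hyperbolicity.

Let $\mathcal A$ be $C^\infty$ or the Gevrey class $\gamma^{(s)}$, and let $\omega_a=\{-a<x_0<a-|x'|^2\}$. We say that the Cauchy problem is \emph{well posed in $\mathcal A$ at the origin} if the following holds for all small $a>0$ and all $t>-a$.
\begin{itemize}
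\item[(i)] If $f\in\mathcal A\cap C_0^\infty(\omega_a)$ vanishes for $x_0<t$, then $Pu=f$ has a solution $u\in\mathcal A(\omega_a)$ vanishing for $x_0<t$.
\item[(ii)] If $u\in C^\infty(\omega_a)$ vanishes for $x_0<t$ and $Pu=0$, then $u=0$.
\end{itemize}
We say \emph{well posed} if this holds, after translation, at every point of $\Omega$. Our main result is the following.

\begin{theorem}\label{thm:main}
If $p$ has analytic coefficients, the following are equivalent.
\begin{itemize}
\item[(a)] $p$ satisfies {\rm(T)}.
\item[(b)] For all analytic lower order terms satisfying {\rm(IP)}, the Cauchy problem is well posed in $\gamma^{(s)}$ for every $s>2$.
\end{itemize}
If the characteristics are at most triple, they are also equivalent to
\begin{itemize}
\item[(c)] For all smooth lower order terms satisfying {\rm(IP)}, the Cauchy problem is well posed in $C^\infty$.
\end{itemize}
\end{theorem}

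It follows from Lemma \ref{lem:cone} and the next two statements.

\begin{theorem}\label{thm:suff}
Let $P$ satisfy {\rm(IP)}. Its lower order terms may be matrices. If {\rm(T$^+$)} holds, the Cauchy problem is well posed in $C^\infty$. If {\rm(T)} holds and the coefficients are in $\gamma^{(s_0)}$, it is well posed in $\gamma^{(s)}$ for every $s>\max(2,s_0)$.
\end{theorem}

\begin{theorem}\label{thm:nec}
Let $p$ have analytic coefficients and let {\rm(T)} fail at a point over the origin. Then there are analytic lower order terms satisfying {\rm(IP)} for which the Cauchy problem at the origin is well posed neither in $C^\infty$ nor in $\gamma^{(s)}$ for large $s$.
\end{theorem}

In multiplicity four and higher we do not know whether (T) alone suffices in $C^\infty$. Theorem \ref{thm:suff} has the following consequence for systems, whose last assertion was conjectured in \cite[Section 2]{N4}.

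\begin{theorem}\label{thm:sys}
Let $\mathcal L=D_0-\sum_{j\ge1}A_j(x)D_j$ be a uniformly symmetrizable system with smooth coefficients whose determinant satisfies {\rm(T$^+$)}. Then the Cauchy problem for $\mathcal L+B$ is well posed in $C^\infty$ for every smooth matrix $B(x)$. This applies in particular to every transversally strictly hyperbolic system whose propagation cones are transversal to the multiple manifold.
\end{theorem}

In Section \ref{sec:est} we prove Theorems \ref{thm:suff} and \ref{thm:sys}. As in \cite{N1}, \cite{KWN}, we use logarithms of time functions as weights, together with Leray's multiplier $\dif_{\xi_0}p$. Our time functions, however, are only Lipschitz and are constructed separately on every scale. The weights are handled by an identity for the FBI transform, of the kind found in \cite{Ma}. In Section \ref{sec:opt} we prove Theorem \ref{thm:nec}. Section \ref{sec:ex} examines condition (T) on two third order symbols.

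\section{Estimates in $C^\infty$ and in Gevrey classes}\label{sec:est}

\subsection{Limit localizations}

By Bronshtein's theorem (\cite{Br}, \cite{W}), the ordered roots of a monic polynomial with real roots and smooth coefficients are locally Lipschitz. Hence so are the $g_j$ and $d_j$. In this subsection $X$ stays in a compact set and $r>0$ is bounded. Put
\[
\Pi_r(X)=\prod_{j=1}^m(d_j(X)+r),
\]
which is comparable to the supremum of $|p|$ on the ball $B(X,r)$.

\begin{lemma}\label{lem:der}
If $a$ is smooth and $|a|\le Cd_{l+1}\cdots d_m$ (the product is $1$ if $l\ge m$), then $|\dif^\alpha a|\le C_\alpha r^{-l-|\alpha|}\Pi_r$. Conversely, this bound for $\alpha=0$ and all $r$ implies the hypothesis.
\end{lemma}

\begin{proof}
On $B(X,r)$ we have $|a|\le Cr^{-l}\Pi_r(X)$. Since $\Pi_r\ge r^m$, the Taylor polynomial of degree $m$ of $a$ at $X$ has the same bound. The equivalence of norms on polynomials gives the estimate for $|\alpha|\le m$, and it is trivial for $|\alpha|>m$. For the converse let $r\to d_{l+1}(X)$.
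\end{proof}

\begin{lemma}\label{lem:blow}
Let $r_\nu\to+0$ and let $X_\nu$ converge. Pass to a subsequence so that $|g_j(X_\nu)|/r_\nu$ is bounded for $j$ in a set $J$ and tends to $\infty$ for $j\notin J$, and let $k=|J|$. Along a further subsequence, $g_j(X_\nu+r_\nu Z)/r_\nu\to\hat g_j(Z)$ locally uniformly for $j\in J$, and
\[
p_\nu(Z)=\frac{p(X_\nu+r_\nu Z)}{r_\nu^k\prod_{j\notin J}g_j(X_\nu)}\longrightarrow q(Z)=\prod_{j\in J}\hat g_j(Z)\quad\text{in }C^\infty .
\]
The function $q$ is a polynomial of degree $k$.
\end{lemma}

\begin{proof}
The Arzel\`a--Ascoli theorem gives locally uniform convergence. The modulus of the denominator is comparable to $\Pi_{r_\nu}(X_\nu)\ge r_\nu^m$. So the derivatives of $p_\nu$ are locally bounded by Lemma \ref{lem:der}, and those of order $>m$ tend to $0$. The degree is $k$ because $\hat g_j$ is Lipschitz and $\hat g_j(Z+t\theta)=\hat g_j(Z)+t$.
\end{proof}

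We call $q$ the \emph{blow-up} at $(X_\nu,r_\nu)$. It is homogeneous exactly when all $\hat g_j(0)$ vanish. Up to constant factors, the limit localizations are therefore the homogeneous blow-ups. For such a $q$:
\begin{itemize}
\item $\Gamma(q)$ is the open convex cone where all $\hat g_j>0$;
\item the order of a zero is the number of $\hat g_j$ vanishing there, and $\Lambda(q)$ is the set of zeros of order $k$;
\item the localization $q_w$ at a zero $w$ is again a limit localization, by a diagonal argument;
\item $k$ is at most the order of $\rho$, and in case of equality $q$ is a multiple of $p_\rho$.
\end{itemize}

For a real function $G$ put $G^\sharp=(-\dif_\xi G,\dif_xG)$, so that $x_0^\sharp=\theta$. A linear form $l$ satisfies $l(X)=-\sigma(X,l^\sharp)$. Hence $l>0$ on $C(q)\setminus\{0\}$ if and only if $l^\sharp\in\Gamma(q)$.

\begin{lemma}\label{lem:cone}
Let $w\in\pm\overline{\Gamma(q)}$ be a zero of a limit localization $q$. If $v\in C(q)$ and $\sigma(v,w)=0$, then $v\in C(q_w)$. Moreover, {\rm(T)} implies {\rm(T$^+$)} if the characteristics are at most triple.
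\end{lemma}

\begin{proof}
Since $q_{-w}=\pm q_w$, we may take $w\in\overline{\Gamma(q)}$. If $Y\in\Gamma(q_w)$, all $\hat g_j(w+tY)$ are positive for small $t>0$. Hence $t\sigma(v,Y)=\sigma(v,w+tY)\le0$.

For the second assertion we only have to exclude a zero $w\in C(q)\setminus\{0\}$ of order $2$ of a cubic $q$. Only one $\hat g_j(w)$ is nonzero, so $w\in\pm\overline{\Gamma(q)}$. Then $w\in C(q_w)\cap\Lambda(q_w)$, contradicting (T).
\end{proof}

Our hypotheses are preserved when we take the adjoint, reverse time, or use $x_0+|x'|^2$ as time variable near the origin. For (IP) this follows from Lemma \ref{lem:der}, because the new term of degree $m-j$ is a sum of smooth multiples of the $\dif^\alpha P_{m-i}$, or of their adjoints, with $|\alpha|\le2(j-i)$. Limit localizations are transformed by linear symplectic maps. Finally, $(x_0+|x'|^2)^\sharp$ is close to $\theta$, so it belongs to the hyperbolicity cone of $p(x,\cdot)$ and to every $\Gamma(q)$.

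We next extend $P$ to $\R^{n+1}$ by means of Nuij's lemma (\cite{Nu}, \cite{W}). It states that if $f(\tau)$ has degree $m$ and real roots, and $r\in\R$, then $(1+r\,d/d\tau)^{m-1}f$ has real roots which are at least $c_m|r|$ apart and lie within $C_m|r|$ of the corresponding roots of $f$.

Let $\eta(x)=\delta\eta_0(x/\delta)$, where $\eta_0\ge0$ vanishes exactly for $|x|\le1$ and equals $1$ for $|x|\ge2$. Let $\chi_0=1$ for $|x|\le3/2$ and $\chi_0=0$ for $|x|\ge2$. In the Gevrey case we may assume $s_0>1$, and we take both functions in $\gamma^{(s_0)}$. Set
\[
\tilde p=(1-\eta(x)^2|\xi'|^2\dif_{\xi_0}^2)^{m-1}p(\chi_0(x/\delta)x,\xi),\qquad
\tilde P_{m-j}=\chi_0(x/\delta)P_{m-j}\quad(j\ge1).
\]
The new operator equals $P$ for $|x|\le\delta$ and is strictly hyperbolic for $|x|>\delta$. For $|x|\ge2\delta$ it is homogeneous with constant coefficients. For $|x|\le3\delta/2$ we have $\tilde g_j=g_j+O(\eta|\xi'|)$ and $\tilde d_2\ge c\eta|\xi'|$. Hence $d_j\le C\tilde d_j$ for $j\ge2$, and (IP) persists.

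If a blow-up of $\tilde p$ is a limit localization of degree $\ge2$, then $\eta(x_\nu)=o(r_\nu)$. Since $\eta\geq 0$, also $\nabla\eta(x_\nu)\to0$. Thus $\eta(x_\nu+r_\nu z)=o(r_\nu)$, and the blow-up is also one of $p$. So (T) and (T$^+$) persist.

\emph{Until the end of Section \ref{sec:apriori} we work with the extended operator and drop the tildes.} The $g_j$ have a Lipschitz constant $C_0\ge1$ on $\{|\xi|\le7\}$ which is independent of $\delta$. Indeed the roots are Lipschitz functions of $(\chi_0(x/\delta)x,\xi',\eta)$.

\subsection{Construction of the weight}

Put $d_{m+1}=1$ and, for $0<\ep\le1$, $\Delta_k=d_k+\ep$. We first treat a region in which $k$ roots are separated from the others.

\begin{lemma}\label{lem:local}
Assume {\rm(T)} and let $\mathcal K\subset\{\xi\ne0\}$ be compact. There is $\kappa>0$ with the following property. Let $2\le k\le m$, $X_0\in\mathcal K$, $R=\kappa d_{k+1}(X_0)>0$ and $d_k(X_0)\le R$. Let $J$ be the set of the $k$ indices with $|g_j(X_0)|\le R$. Then for every $\ep$ there is a Lipschitz function $w$ on $B=B(X_0,R)$ such that
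\begin{itemize}
\item[(a)] $\lr{\nabla g_j(X'),w^\sharp(X)}\ge\kappa|\nabla w(X)|$ for $j\in J$ and almost all $X,X'\in B$;
\item[(b)] $\kappa/\Delta_k\le|\nabla w|\le1/(\kappa\ep)$ and $|w|\le\log(\Delta_k/(\kappa\ep))$;
\item[(c)] if {\rm(T$^+$)} holds, then $|w|\le1/\kappa$ wherever $d_2\le\kappa\Delta_k$.
\end{itemize}
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $B_\nu=B(X_\nu,R_\nu)$ with $\kappa_\nu\to0$, with $k$ and $J$ fixed, and with $X_\nu$ convergent. Choose $R_\nu\ll r_\nu\ll d_{k+1}(X_\nu)$. The blow-up $q$ at $(X_\nu,r_\nu)$ is a limit localization of degree $k$, and in the variable $Z$ the balls $B_\nu$ shrink to $0$. For large $\nu$ we shall construct $w$ with constants independent of $\nu$ and $\ep$. This is a contradiction.

\emph{Step 1.} We claim that, for $e$ in a compact subset of $\Gamma(q)$ and large $\nu$,
\begin{equation}\label{eq:mono}
\lr{\nabla g_j,e}\ge c>0\quad\text{a.e. in }B_\nu,\qquad j\in J .
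\end{equation}
This is a uniform version of the semicontinuity of the cones in \cite{W}. Work in the variable $Z$, near $Z=0$. The function $t\mapsto p_\nu(Z+te)$ has a nonvanishing $k$-th derivative on $[-1,1]$, so it has at most $k$ zeros there, counted with multiplicity. Each of the $k$ factors $g_j$, $j\in J$, is negative at $t=-1$ and positive at $t=1$. A common zero of $l$ of them has multiplicity at least $l$, since they are Lipschitz. Hence each has exactly one zero.

Translation along $\theta$ adds a constant to $g_j$. We may thus start at a zero of $g_j$, and we conclude that $g_j$ increases in the direction $e$ at every point of $B_\nu$. Applying this to $e-c\theta$ gives \eqref{eq:mono}.

\emph{Step 2.} Let $i=2$ if (T$^+$) holds, and $i=k$ otherwise. Let $z_0$ denote the $x_0$ component of $Z$; it is positive on $C(q)\setminus\{0\}$. For small $\vartheta>0$ consider the closed convex cone
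\[
C'=\{Z\mid\dist(Z,C(q))\le\vartheta z_0\}.
\]
On $C'$ we have $z_0\ge c|Z|$, and $q$ has no zero of order $\ge i$ in $C'\setminus\{0\}$. We claim that for large $\nu$
\begin{equation}\label{eq:two}
d_i(X)+d_k(Y)\ge c|X-Y|\qquad\text{if }X,Y\in B_\nu,\quad X-Y\in\pm C'.
\end{equation}
If not, blow up at $(Y,|X-Y|)$ along a sequence for which the ratio of the left side to $|X-Y|$ tends to $0$. The result is homogeneous of degree $k$ and has the same $k$-th derivatives as $q$, so it equals $q$. But it has a zero of order $\ge i$ at a unit vector of $\pm C'$. This proves \eqref{eq:two}.

\emph{Step 3.} Let $X$, $Y_+\in X+C'$ and $Y_-\in X-C'$ belong to $B_\nu$. Then $Y_+-Y_-\in C'$ and $|Y_+-Y_-|\ge c(|Y_+-X|+|Y_--X|)$. Since $\Delta_k$ is Lipschitz, \eqref{eq:two} gives, with $0<c_1\le1$,
\begin{equation}\label{eq:sum}
\Delta_k(Y_+)+\Delta_k(Y_-)\ge c_1\big(\Delta_k(X)+|Y_+-X|+|Y_--X|\big).
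\end{equation}
If (T$^+$) holds and $d_2(X)\le\kappa_\nu\Delta_k(X)$, then \eqref{eq:two} gives in the same way
\begin{equation}\label{eq:each}
\Delta_k(Y_\pm)\ge c_1\big(\Delta_k(X)+|Y_\pm-X|\big).
\end{equation}
Let $\phi(Z)=C_1\dist(Z,C(q))-c_1z_0$, with $C_1$ so large that $\phi(Z)\ge C_0|Z|$ outside $C'$. Define
\[
a_\pm(X)=\inf_{Y\in B_\nu}\big(\Delta_k(Y)+\phi(\pm(Y-X))\big)\le\Delta_k(X).
\]
Points $Y\notin X\pm C'$ contribute at least $\Delta_k(X)$ and may be ignored. Therefore $a_++a_-\ge c_1\Delta_k$ by \eqref{eq:sum}. In the situation of \eqref{eq:each}, both $a_\pm\ge c_1\Delta_k$.

Since $\phi$ is subadditive, the differentials of $a_+$ and $-a_-$ belong to the compact set of linear forms $l\ge-\phi$. These forms are positive on $C(q)\setminus\{0\}$, so \eqref{eq:mono} applies to $e=l^\sharp$. Now put
\[
w=\log\max(a_+,c_1\ep/4)-\log\max(a_-,c_1\ep/4).
\]
Almost everywhere $dw$ is a combination of two such forms with coefficients in $[0,4/(c_1\ep)]$, and one of the coefficients is at least $1/\Delta_k$. Both maxima lie between $c_1\ep/4$ and $\Delta_k$. Properties (a), (b) and (c) follow.
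\end{proof}

Call a vector $Y$ \emph{$(\kappa,R)$-timelike at $X$} if $\lr{\nabla g_j,Y}\ge\kappa|Y|$ a.e. in $B(X,\min(R,1))$ for every $j$ with $|g_j(X)|\le R$. These vectors form a closed convex cone. If $R\ge d_1(X)$, the length of a sum of them is at least $\kappa/C_0$ times the sum of their lengths, and likewise for averages.

\begin{proposition}\label{prop:weight}
Assume {\rm(T)}. There is $\kappa>0$ such that the following holds for every $K\ge1$ and all small $h>0$, with $\ell=\log(1/h)$. There are a number $H$ with $K\le H\le C_K\ell^{2m+2}$ and a real function $G_0\in C_0^\infty(\{|x|<3\delta\})$ such that, with $\ep=(hH)^{1/2}$,
\[
|G_0|\le H,\qquad h|\nabla G_0|\le\ep,\qquad|\dif^\alpha G_0|\le h^{-|\alpha|/2}\quad(2\le|\alpha|\le10m).
\]
At every $X$ with $1/8\le|\xi|\le5$, the vector $Y_1=h(G_0+Hx_0)^\sharp$ is $(\kappa,K(d_1+\ep))$-timelike and satisfies $|Y_1|(d_2+|Y_1|)\ge Kh$. Under {\rm(T$^+$)} one can take $H\le C_K\ell$.
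\end{proposition}

\begin{proof}
We work where $1/9\le|\xi|\le6$. Let $\kappa_1$ be given by Lemma \ref{lem:local} for the part $|x|\le2\delta$ of this set. Choose $c_2>0$ small in terms of $\kappa_1$, $K$ and $\delta$. The constants $c,C$ below may depend on $c_2$. Let $L$ be a large constant if (T$^+$) holds, and a large multiple of $\ell$ otherwise. Put $H=L^{2m+1}\ell$.

For $2\le k\le m$ let $S_k=\{\Delta_k\le c_2d_{k+1}\}$, which lies in $\{|x|\le2\delta\}$. Let $S_{m+1}$ be the whole region. Outside $S_k$ we have $\Delta_{k+1}\le C\Delta_k$. Cover $S_k$ by balls $B=B(X_0,c_2d_{k+1}(X_0))$, $X_0\in S_k$, whose doubles have bounded overlap. This is possible because the radius has a small Lipschitz constant. We call these the balls of level $k$; their radii are at least $\ep$.

Take standard cut-off functions $\chi_B\ge0$, equal to $1$ on $B$ and supported in $2B$, and take $w_B$ from Lemma \ref{lem:local}. Define
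\[
F=Hx_0+\sum_{k=2}^mL^{m+k}\sum_{B\text{ of level }k}\chi_BW_B,\qquad W_B=w_B+\ell\arctan w_B .
\]
The vector $F^\sharp$ is the sum of the \emph{main terms} $H\theta$ and $L^{m+k}\chi_BW_B^\sharp$, and of the \emph{errors} $L^{m+k}W_B\chi_B^\sharp$. We assign level $m+1$ to $H\theta$.

On $3B$, the quantity $d_1+\ep$ is at most a fixed multiple of the radius of $B$. The ball of Lemma \ref{lem:local} is $\kappa_1/c_2$ times larger than $B$. So for small $c_2$, every main term at a point $X'$ is $(\kappa_1,K(d_1(X)+\ep))$-timelike at all $X$ with $|X-X'|\le\ep$. In particular, the sum of the main terms dominates each of them.

An error of level $k$ at $X\in2B$ is at most $CL^{m+k}\ell/\Delta_{k+1}$. Let $l>k$ be the first index with $X\in S_l$. Then $\Delta_l\le C\Delta_{k+1}$, and there is a main term of level $l$ of length at least $cL^{m+l}/\Delta_l$. Under (T$^+$) its length is even at least $cL^{m+l}\ell/\Delta_l$. This is clear for $l=m+1$. For $l\le m$ it follows from Lemma \ref{lem:local}(c), since $d_2\le d_k\le\kappa_1d_{k+1}\le\kappa_1\Delta_l$ on $2B$. By the choice of $L$, the errors are thus as small as we please compared with the sum of the main terms. Hence $F^\sharp$ is timelike in the above sense with $\kappa=\kappa_1/2$.

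Now take the first $l\ge2$ with $X\in S_l$. Then $\Delta_l\le C\Delta_2$, and so
\[
|\nabla F|\ge cL^{m+2}/\Delta_2 .
\]
Where $d_2=O(\ep)$, the corresponding $w_B$ is bounded by Lemma \ref{lem:local}(b). There we get $|\nabla F|\ge cL^{m+2}\ell/\ep$.

Let $G_0$ be a mollification of $F-Hx_0$ on the scale $\ep$. The timelike character and the lower bounds survive averaging. If $d_2\ge\ep$, we obtain $|Y_1|d_2\ge cL^{m+2}h$. If $d_2\le\ep$, we obtain $|Y_1|^2\ge cL^3\ell h$. Finally,
\[
|\dif^\alpha G_0|\le C_\alpha L^{2m}\ell\,\ep^{-|\alpha|}=C_\alpha L^{-1}h^{-1}\ep^{2-|\alpha|}.
\]
All the assertions follow when $L$ is large.
\end{proof}

\subsection{The a priori estimate}\label{sec:apriori}

Put $M=9m$ and $p'=\dif_{\xi_0}p$. For complex $Z$ write
\[
a[X;Z]=\sum_\beta\dif^\beta a(X)Z^\beta/\beta!,
\]
where $\dif^\beta=\dif_x^{\beta'}\dif_\xi^{\beta''}$ and the sum is over $|\beta'|<M$, $|\beta''|\le m$.

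\begin{lemma}\label{lem:pos}
For every $\kappa>0$ there is $K_1$ with the following property. Let $|\xi|\le5$ and $Z=Y'-iY$, with $y=|Y|>0$ and $|Y'|\le y/\kappa$. Assume that $|Z+i\tg\theta|\le1/K_1$ for some $\tg\in[0,2]$, and that $Y$ is $(\kappa,K_1(d_1+y))$-timelike at $X$. Then
\begin{equation}\label{eq:pos}
-\im\big(p[X;Z]\,\overline{p'[X;Z]}\big)\ge y\Phi^2/K_1,\qquad\Phi=\prod_{j\ge2}(d_j(X)+y).
\end{equation}
\end{lemma}

\begin{proof}
Take counterexamples with $K_1\to\infty$. Since the coefficients are constant for large $x$, we may assume that $X$, $y$ and $e=Y/y$ converge.

If $y\to y_0>0$, the left side tends to $y_0\sum_j\prod_{i\ne j}(g_i^2+y_0^2)>0$. If $y\to0$ but $d_1$ has a positive limit, the left side divided by $y$ tends to
\[
-p^2\dif_e(p'/p)=-p^2\dif_e\sum_j g_j^{-1}\ge\kappa p^2\sum_j g_j^{-2}>0 .
\]
Both cases give a contradiction.

There remains the case $r=d_1+y\to0$. Let $q$ be the blow-up at $(X,r)$; it has degree $k\ge1$. We may assume that $t=y/r$ and $V=Y'/r$ converge. Since $\Pi_r$ is comparable to $r\Phi$, it suffices to show that
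\[
-t^{-1}\im\big(p_\nu[0;V-ite]\,\overline{p_\nu'[0;V-ite]}\big)
\]
has a positive limit. This expression is a polynomial in $t,V,e$ and the Taylor coefficients of $p_\nu$. So its limit is the same expression for $q$.

We have $\kappa\le\dif_e\hat g_j\le C_0$. Hence $z\mapsto\hat g_j(V+a\theta+ze)$ has exactly one real zero $z_j(a)$, and $1/C_0\le-z_j'(a)\le1/\kappa$ a.e. It follows that $q(V+a\theta+ze)=c\prod_j(z-z_j(a))$ with a real constant $c\ne0$. Differentiate in $a$ and let $a\to0$ along a suitable sequence. This gives
\[
(q'/q)(V+ze)=\sum_j\frac{w_j}{z-z_j},\qquad z_j=z_j(0),\quad w_j\ge1/C_0 .
\]
The limit is therefore $c^2\sum_jw_j\prod_{i\ne j}(t^2+z_i^2)$. It is positive if $t>0$. If $t=0$, then $V=0$ and $|\hat g_j(0)|\ge1$ for all $j$. So no $z_j$ vanishes, and the limit is again positive.
\end{proof}

Let $\varpi(\lambda)=\log(1+\lambda)$ in the $C^\infty$ case and $\varpi(\lambda)=\lambda^{1/s}$ in the Gevrey case. With $e_0=(1,0,\dots,0)$ put
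\[
\lr{\xi}_\gamma=(\gamma^2+|\xi|^2)^{1/2},\qquad\|u\|_b=\|e^{b\varpi(\lr{D}_\gamma)}u\|,\qquad P_\gamma=P(x,D-i\gamma e_0).
\]

\begin{proposition}\label{prop:est}
Assume the hypotheses of Theorem \ref{thm:suff} and let $\delta$ be small. Let $b$ be sufficiently large in the $C^\infty$ case, and let $b>0$ be arbitrary in the Gevrey case. Then there are $C$ and $\gamma_b$ such that
\begin{equation}\label{eq:est}
\|u\|_{-10b}\le C\|P_\gamma u\|_{-b},\qquad u\in H^m(\R^{n+1}),\quad\gamma\ge\gamma_b .
\end{equation}
\end{proposition}

\begin{proof}
We may take $u\in\mathcal S$. Let $h>0$ satisfy $\tg=h\gamma\le2$, so that $h$ is small. Put $\varpi_h=\varpi(1/h)$ and $[\xi]=(\tg^2+|\xi|^2)^{1/2}$.

\emph{Step 1: the weight.} Take smooth functions $\psi,\chi$ of $[\xi]$ with values in $[0,1]$. Let $\psi$ vanish on $[1/2,3]$ and equal $1$ outside $[1/3,4]$. Let $\chi$ equal $1$ on $[1/3,4]$ and have support in $(1/4,5)$. Fix $\kappa_0\in(0,1]$ with $\kappa_0|\nabla\psi|\le1/(4C_0)$. Let $\tau(x_0)$ be smooth and nondecreasing, equal to $x_0$ for $|x_0|\le3\delta$, constant near $\pm\infty$, and bounded by $4\delta$ in modulus. Define
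\begin{gather*}
G=G_0+A(\tau+\kappa_0\psi)+10bW,\\
A=71b\varpi_h/\kappa_0,\qquad W(\xi)=\varpi\big(\max(7,|\xi|+2)/h\big).
\end{gather*}
Note that $W$ is constant for $|\xi|\le5$.

We first fix $\delta$ so that $4\delta A\le b\varpi_h/8$. The constant $K$ of Proposition \ref{prop:weight} will be fixed in Step 3, independently of $b$. The assumption on $b$ then ensures, for small $h$, that
\begin{equation}\label{eq:sizes}
H\le b\varpi_h/8,\qquad h^{-2m}\le e^{b\varpi_h/2},\qquad hA\le h^{1/2}\le\ep\le h^{1/3}.
\end{equation}
In particular $h|\nabla G|\le C\ep$. On $\supp\chi$ we have $|\dif^\alpha G|\le2h^{-|\alpha|/2}$ for $2\le|\alpha|\le10m$. Moreover
\begin{equation}\label{eq:temp}
|G(x,\xi-h\zeta)-G(x,\xi)|\le C(1+\varpi(|\zeta|)).
\end{equation}
For $G_0$, use the bound $\ep|\zeta|$ if $|\zeta|\le h^{-1/3}$ and the bound $2H$ otherwise. For the other terms, use the concavity of $\varpi$.

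On $\supp\chi$ put
\[
Y=hG^\sharp+\tg\theta,\qquad Z=h\nabla G-iY .
\]
Put $y=|Y|$ if $|x_0|\le3\delta$, and $y=\tg+hA\tau'$ otherwise. Let $\mu=d_2+y$. We claim that \eqref{eq:pos} holds and that
\begin{equation}\label{eq:ymu}
h|\nabla G|+\tg\le C\mu,\qquad y\mu\ge cKh,\qquad y\ge h .
\end{equation}
Here $c$, $C$ and $K_1$ are independent of $K$ and $b$, provided that $K$ and then $\gamma$ are large.

For $|x_0|\le3\delta$, the vector $Y-Y_1=(\tg+h(A-H))\theta+hA\kappa_0\psi^\sharp$ is $(1/3,\infty)$-timelike, and $|Y_1|\le2\ep$. If $\tg$ exceeds a large fixed multiple of $\ep$, then $Y$ is $(1/4,\infty)$-timelike and $y\ge\tg/2\ge\ep$. Otherwise $y\le C\ep$ and $|\xi|\ge1/8$, and Proposition \ref{prop:weight} applies to $Y_1$. In both cases we obtain \eqref{eq:ymu}, and \eqref{eq:pos} follows from Lemma \ref{lem:pos}.

For $|x_0|>3\delta$, the symbol $p$ is strictly hyperbolic and independent of $x$, so $\mu\ge c$. Also $y\ge h\gamma$. The left side of \eqref{eq:pos} equals $y\sum_j\prod_{l\ne j}(g_l^2+y^2)$, evaluated at $\xi+h\dif_\xi G$, and this is at least $cy$. The claim is proved.

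\emph{Step 2: an identity.} We use the isometric FBI transform
\[
Tu(x,\xi)=c_h\int e^{i(x-z)\xi/h-|x-z|^2/2h}u(z)\,dz,
\]
and we put $v=Tu$ and $\mathcal D=\frac h2(\dif_\xi-i\dif_x)$. Direct differentiation gives
\begin{gather*}
T(zu)=(x+ih\dif_\xi)Tu,\qquad T(hDu)=(\xi+h\dif_\xi)Tu,\\
(h\dif_\xi Tu_1)\,\overline{Tu_2}=\mathcal D\big(Tu_1\overline{Tu_2}\big).
\end{gather*}
So applying $z$ or $hD$ to $u_1$ amounts to applying $x+i\mathcal D$ or $\xi+\mathcal D$ to $Tu_1\overline{Tu_2}$.

We compute $T(h^mP_\gamma u)$ at $X$, where $h^mP_\gamma=\sum_kh^kP_{m-k}(z,hD-i\tg e_0)$. Replace the coefficients by their Taylor polynomials of degree $M-1$ at $x$, and call the resulting error $R(X)$. Then expand in powers of $z-x$ and $hD-i\tg e_0-\xi$. We obtain
\begin{equation}\label{eq:id}
\begin{split}
T(h^mP_\gamma u)\,\bar v={}&\sum_\beta\frac{\dif^\beta p}{\beta!}(i\mathcal D)^{\beta'}(\mathcal D-i\tg e_0)^{\beta''}|v|^2\\
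&+\sum c_{\alpha\beta jl}\,h^{j+k}\tg^{\,l}\,\dif^\beta P_{m-k}\,\mathcal D^\alpha|v|^2+R\bar v .
\end{split}
\end{equation}
The second sum is finite, with $j+k\ge1$ and $|\beta|=2j+l+|\alpha|$. The factor $h^j$ comes from commuting $\mathcal D$ with the coordinates. For matrix lower order terms, the products of the components of $v$ and $\bar v$ replace $|v|^2$ in the second sum, and nothing else changes.

To estimate $R$, note that for every $\xi^0$ the function $v$ is the product of $e^{ix\xi^0/h-|\xi-\xi^0|^2/2h}$ and a holomorphic function of $x-i\xi$. Let $v^*(X)$ be the quadratic mean of $|v|$ on $B(X,h/\ep)$. Cauchy's inequalities give $|(h\dif_\xi)^\alpha v|\le C_\alpha\ep^{|\alpha|}v^*$. Since $h|\nabla G|\le C\ep$, we also have $\|e^{-G}v^*\|\le C\|e^{-G}v\|$.

Up to an additive constant, each coefficient is of the form $\int\hat a(\zeta)e^{iz\zeta}d\zeta$, with $\int|\hat a|e^{C\varpi(|\zeta|)}d\zeta<\infty$ for every $C$. Furthermore $T(e^{i(z-x)\zeta}u)(x,\xi)=Tu(x,\xi-h\zeta)$. Taylor's formula in $\zeta$ therefore bounds $|R|$, for $|\xi|\le5$, by a finite sum of terms
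\[
C\ep^M\int|\hat a(\zeta)|(1+|\zeta|)^{M+m}\int_0^1v^*(x,\xi-th\zeta)\,dt\,d\zeta .
\]
By \eqref{eq:temp} and \eqref{eq:sizes},
\begin{equation}\label{eq:rem}
\|e^{-G}R\|_{L^2(|\xi|\le5)}\le Ch^{3m}\|e^{-G}v\| .
\end{equation}

\emph{Step 3: the multiplier.} Multiply \eqref{eq:id} by $\chi fe^{-2G}$, where $f=\overline{p'[X;Z(X)]}$, and integrate by parts to remove all derivatives from $|v|^2$. We have $-\mathcal De^{-2G}=2(\mathcal DG)e^{-2G}$ and $(2i\mathcal DG,\,2\mathcal DG-i\tg e_0)=Z$. So the terms of the first sum in which every $\mathcal D$ falls on the exponential add up to
\[
\int\chi\,p[X;Z]\,\overline{p'[X;Z]}\,e^{-2G}|v|^2 .
\]

Consider the other terms in which $\chi$ is not differentiated. Since $\Pi_\mu$ is comparable to $\mu\Phi$, Lemma \ref{lem:der} gives
\[
|\dif^\beta P_{m-k}|\le C\mu^{1-2k-|\beta|}\Phi,\qquad 0\le k\le m .
\]
We have $\mu\ge h^{1/2}$ and $|Z|\le C\mu$. For the $\alpha\ne0$ that occur, $|\dif^\alpha Z|\le Ch^{(1-|\alpha|)/2}$. Hence $|f|\le C\Phi$ and, for $\alpha\ne0$,
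\[
|\mathcal D^\alpha f|\le Ch\mu^{|\alpha|-2}\Phi,\qquad
|e^{2G}(-\mathcal D)^\alpha e^{-2G}-(2\mathcal DG)^\alpha|\le Ch\mu^{|\alpha|-2}.
\]
If every $\mathcal D$ and every $\tg$ is counted as $\mu$, each term of the first sum has size $\mu\Phi^2$. Each of the other terms gains at least a factor $h/\mu^2$. The gain comes from $j+k\ge1$, or from a derivative falling on the symbol, on $f$ or on $\mathcal DG$. By \eqref{eq:ymu} the coefficient of $\chi e^{-2G}|v|^2$ in these terms is at most
\[
Ch\Phi^2/\mu\le C'y\Phi^2/K,
\]
with $C'$ independent of $K$ and $b$. We fix $K$ so large that this is at most half the right side of \eqref{eq:pos}.

The terms containing a derivative of $\chi$ are bounded by $Ce^{-2G}|v|^2$ and are supported where $\psi=1$. Take imaginary parts, and use $y\Phi^2\ge h^{2m}$, \eqref{eq:rem} and the fact that $\chi=1$ wherever $\psi\neq1$. We obtain
\begin{equation}\label{eq:fbi}
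\|e^{-G}v\|\le Ch^{-2m}\big(\|e^{-G}TP_\gamma u\|_{L^2(|\xi|\le5)}+\|e^{-G}v\|_{L^2(\psi=1)}\big).
\end{equation}

\emph{Step 4: summation.} We have
\[
\int|Tu(x,\xi)|^2dx=(\pi h)^{-(n+1)/2}\int e^{-|\xi-h\eta|^2/h}|\hat u(\eta)|^2d\eta .
\]
Since $W(h\eta)\ge\varpi(\lr\eta_\gamma)$ and $|\nabla W|\le h^{-1/2}$, this gives $\|e^{-b'W}Tu\|\le C_{b'}\|u\|_{-b'}$ for $b'>0$. It also gives $\|u_h\|\le C\|v\|_{L^2(\psi=0)}$, where $u_h$ is the part of $u$ with frequencies $1\le h\lr\eta_\gamma\le2$.

In \eqref{eq:fbi} we have $|G_0+A\tau|\le b\varpi_h/4$, and $W\le7\varpi_h$ for $|\xi|\le5$. With \eqref{eq:sizes} and the choice of $A$ we conclude that
\[
\|u_h\|\le Ce^{8b\varpi_h}\|P_\gamma u\|_{-b}+C\|u\|_{-10b}.
\]
Multiply by $e^{-10b\varpi_h}$ and sum over the dyadic $h\le2/\gamma$. For large $\gamma$ the last term is absorbed, and \eqref{eq:est} follows.
\end{proof}

\subsection{Proof of Theorems \ref{thm:suff} and \ref{thm:sys}}

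\begin{proof}[Proof of Theorem \ref{thm:suff}]
We first show that the extended operator is causal. Suppose that $e^{-\gamma x_0}u\in H^m$ for all large $\gamma$, and that $Pu=0$ for $x_0<t$. By \eqref{eq:est}, $\|e^{-\gamma(x_0-t)}u\|_{-10b}$ stays bounded as $\gamma\to\infty$. Let $\varphi$ be a test function supported in $\{x_0<t\}$, taken in $\gamma^{(s_0)}$ in the Gevrey case. Then $\|e^{\gamma(x_0-t)}\varphi\|_{10b}\to0$ by the Paley--Wiener theorem. Hence $u=0$ for $x_0<t$.

Now let $f$ be as in (i). Then $\|e^{-\gamma x_0}f\|_{10b}$ is finite, for all $b$ in the $C^\infty$ case and for small $b$ in the Gevrey case. The estimate \eqref{eq:est} also holds for $(P_\gamma)^*$, by time reversal. The Hahn--Banach theorem gives a solution of $Pu=f$ with $\|e^{-\gamma x_0}u\|_b<\infty$.

For $x_0\ll0$ and almost every $\xi'$, the Fourier transform of $u$ in $x'$ is a combination of the functions $e^{i\lambda_j(\xi')x_0}$. Since $e^{-\gamma x_0}u\in L^2$, it vanishes. Causality therefore applies, and $u=0$ for $x_0<t$. It also shows that $u$ does not depend on $b$. So $u\in\mathcal A$, which proves (i).

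For (ii), use $y_0=x_0+|x'|^2$ as time variable and extend $P$ in these coordinates. Let $a'<a$, and let $\chi(y_0)$ equal $1$ for $y_0\le a'$ and $0$ near $a$. Then $\chi u\in C_0^\infty(\omega_a)$ and $P(\chi u)=0$ for $y_0<a'$. By causality $u=0$ there.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sys}]
Let $p=\det\mathcal L$, and let $\mathcal M=p\mathcal L^{-1}$ be the adjugate of the symbol. Uniform symmetrizability gives $|\mathcal L^{-1}|\le C/d_1$, that is, $|\mathcal M|\le Cd_2\cdots d_m$. The operators $(\mathcal L+B)\mathcal M(x,D)$ and $\mathcal M(x,D)(\mathcal L+B)$ have principal symbol $pI$. Their terms of degree $m-j$ are linear in the $\dif^\alpha\mathcal M$ with $|\alpha|\le j$. Since $1+j\le2j$ for $j\ge1$, they satisfy (IP) by Lemma \ref{lem:der}. Theorem \ref{thm:suff} for the first operator gives existence, and for the second it gives uniqueness.

For a transversally strictly hyperbolic system, the multiple set $\Sigma$ is a manifold on which the multiplicity $k$ is locally constant, and $p_\rho$ is strictly hyperbolic modulo $T_\rho\Sigma$. Such a system is uniformly symmetrizable (\cite{MN}, see also \cite{N4}). Blowing up at the nearest point of $\Sigma$ shows that $d_2\ge c\dist(\cdot,\Sigma)\ge c'd_k$ near $\rho$. So every limit localization at $\rho$ of degree $\ge2$ has degree $k$ and is a multiple of $p_\rho$. Its multiple zeros form $T_\rho\Sigma$. Thus (T$^+$) is exactly the condition $C(p_\rho)\cap T_\rho\Sigma=\{0\}$.
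\end{proof}

\section{Optimality of the transversality condition}\label{sec:opt}

Let (T) fail at $\rho$. Among the non transversal limit localizations at $\rho$ of degree $\ge2$, choose $q$ of smallest degree $k$. Write $\Gamma=\Gamma(q)$ and $\Lambda=\Lambda(q)$, and take $v\in C(q)\cap\Lambda$ with $x_0(v)=1$.

The linear forms $t=x_0$ and $\tau=-\sigma(v,\cdot)$ can be completed to linear symplectic coordinates in which $v=\dif_t$ and $\theta=\dif_\tau$. Then $q$ is independent of $t$. Moreover $\tau>0$ on $\Gamma$, and hence $\tau=0$ on $\Lambda$. Weyl quantization is denoted by a superscript $W$.

\subsection{Two model operators}

We call the coordinate functions and the derivatives $D_j$ on $\R^{n+1}$ \emph{letters}. An operator $L$ with polynomial coefficients is called \emph{unstable} if there are
\begin{itemize}
\item a vector space $\mathcal E$ on which the letters act with the usual commutation relations,
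\item a linear map $\iota:\mathcal E\to C^\infty(\R_t;\mathcal S(\R^n))$ commuting with the letters,
\item a linear map $E:\mathcal E\to\mathcal E$ with $LE=1$,
\item an element $F\in\mathcal E$ with $L\iota F=0$ and $\iota F\not\equiv0$ in $\{t<0\}$,
\end{itemize}
such that every product $\mathcal W$ of $b$ factors, each a letter or $E$, satisfies
\begin{equation}\label{eq:word}
\|\iota\mathcal WF\|_{L^2(t<1)}\le C^{b+1}b!^C .
\end{equation}
We obtain an unstable operator from $q$ in each of two cases. Let $\Lambda^\sigma$ be the symplectic orthogonal of $\Lambda$.

\medskip
\emph{Case A: there is $w\in\overline\Gamma\cap\Lambda^\sigma$ with $w\notin\Lambda$.} Then $\tau(w)=0$, so $w\in\dif\Gamma$ is a zero of $q$ of order less than $k$. By Lemma \ref{lem:cone}, $v\in C(q_w)\cap\Lambda(q_w)$. Since $k$ is minimal, $q_w$ is linear, and hence $q_w=a\tau$ with $a>0$.

One factor $\hat g_j$ vanishes at $w$ and the others are positive. Therefore $\dif_\tau^2q(w)>0$. Also $q\le0$ on $\{\tau=0\}$ near $w$, because this hyperplane does not meet $\Gamma$. Denote the remaining coordinates by $(z,\zeta)$. For a suitable imaginary $c$, as $\mu\to\infty$,
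\begin{equation}\label{eq:A}
a^{-1}\mu^{2-k}(q+c\,\dif_\tau^2q)\big(\mu w+(\mu t,z;\tau/\mu,\zeta)\big)=\tau+Q(z,\zeta)+i+O(\mu^{-1})
\end{equation}
coefficientwise, where $Q\le0$ is a quadratic form.

\begin{lemma}\label{lem:A}
The operator $L=D_t+Q^W+i$ is unstable.
\end{lemma}

\begin{proof}
Take $\mathcal E=C^\infty(\R;\mathcal S)$ and $\iota\varphi=e^te^{-itQ^W}\varphi(t)$. Then $L$ acts on $\varphi$ as $-i\dif_t$. So we take $E=i\int_0^t$ and $F=e^{-|z|^2}$.

The letter $D_t$ acts as $-i\dif_t-Q^W-i$. The letters $z_j$ and $D_{z_j}$ act as linear forms in $(z,D_z)$ whose coefficients are entries of the Hamilton flow $e^{tH_Q}$. Since $Q$ is semidefinite, $|H_Q|^2\le C|Q|$, and $Q$ is conserved by the flow. So the $l$-th derivatives of these entries are $O(C^l(1+|t|))$. By induction, $\mathcal WF$ is $F$ times a polynomial in $z$ of degree $\le2b$ with coefficients bounded by $C^{b+1}b!^C(1+|t|)^b$. The factor $e^t$ now gives \eqref{eq:word}.
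\end{proof}

\emph{Case B: $\overline\Gamma\cap\Lambda^\sigma\subset\Lambda$.} By the normal form of a subspace of a symplectic space, we can choose the coordinates $(t,y,z,y';\tau,\eta,\zeta,\eta')$ so that $\Lambda=\{\tau=0,\ \eta=0,\ z=\zeta=0\}$. Then $q=q(\tau,\eta,z,\zeta)$. The space $V=\R^{2l}$ of the variables $Z=(z,\zeta)$ lies in $\Lambda^\sigma$, so $V\cap\overline\Gamma=\{0\}$. We allow $l=0$. Put $j=\lfloor k/2\rfloor$ and $q_1=\dif_\tau^{2j}q$.

\begin{lemma}\label{lem:B}
For some $c\in\C$ the operator $L=(q+cq_1)^W$ is unstable.
\end{lemma}

We find a non real eigenvalue by the trace method of \cite{CHL} and \cite{HRW}. The nonvanishing of the trace is reminiscent of the absence of lacunas for high powers of a hyperbolic polynomial \cite{ABG}.

\begin{proof}
\emph{Step 1.} The convex set $\Gamma_1=\Gamma\cap(\theta+V)$ is bounded, since $V\cap\overline\Gamma=\{0\}$. For $Y\in\Gamma_1$ and $Z\in V$, hyperbolicity with respect to $Y$ gives
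\[
q(Y+iZ)=q(Y)\prod_{\nu=1}^k(1+i\mu_\nu),\qquad\mu_1\le\dots\le\mu_k .
\]
Since $V$ meets $\pm\overline\Gamma$ only at $0$, we have $\mu_1\le-c_0|Z|$ and $\mu_k\ge c_0|Z|$, with $c_0>0$ locally uniform in $Y$.

The polynomial $q_1$ is either a positive constant or a positive multiple of the linear form $\sum_\nu\hat g_\nu$, which is positive on $\overline\Gamma\setminus\Lambda$. In the second case $\mu_1\le q_1(Z)/q_1(Y)\le\mu_k$, because $Z-\mu_1Y$ and $\mu_kY-Z$ lie in $\overline\Gamma$. In both cases $f=q_1/q$ satisfies
\begin{equation}\label{eq:f}
|f(Y+iZ)|\le f(Y)(1+c_0^2|Z|^2)^{-1/2}.
\end{equation}
By Cauchy's theorem, $I_N=\int_Vf(Y+iZ)^NdZ$ is independent of $Y\in\Gamma_1$ when $N>2l$.

The function $f$ tends to $+\infty$ at the boundary of $\Gamma_1$, so it has a minimum at some $Y_*\in\Gamma_1$. Substitute $Z/\sqrt N$ for $Z$ and use dominated convergence, which \eqref{eq:f} justifies. We get
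\[
N^lf(Y_*)^{-N}I_N\longrightarrow\int_V\exp\Big(-\frac{f''(Y_*)(Z,Z)}{2f(Y_*)}\Big)dZ>0 .
\]
Fix $N>2l$ with $I_N\ne0$.

\emph{Step 2.} Regard $q^W$ and $q_1^W$ as operators in $z$ depending on the parameters $(\tau,\eta)$. The function
\[
\mathfrak m(Z)=|q(Z-i\theta)|=\prod_\nu(1+\hat g_\nu(Z)^2)^{1/2}
\]
is an order function. As in Lemma \ref{lem:der}, all derivatives of $q$ are $O(\mathfrak m)$ for bounded $(\tau,\eta)$.

We use the following facts about the $\hbar$-Weyl calculus \cite[Chapters 7--9]{DS}. An elliptic symbol $a\in S(\mathfrak m)$ defines, for small $\hbar$, an operator which is invertible from the associated Sobolev space onto $L^2$. The inverse has symbol $1/a+O(\hbar)$ in $S(1/\mathfrak m)$. More generally, any inverse between these spaces of an operator with symbol in $S(\mathfrak m)$ has a symbol in $S(1/\mathfrak m)$. A symbol in $S(\lr Z^{-N})$ gives a trace class operator, whose trace is $(2\pi\hbar)^{-l}$ times its integral.

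At $\tau=-iR$, $\eta=0$, the operator $R^{-k}q^W$ is unitarily equivalent to the $\hbar$-quantization of $q(Z-i\theta)$, with $\hbar=R^{-2}$. So $\mathsf K(\tau)=q_1^W(q^W)^{-1}$, taken at $\eta=0$, is defined and holomorphic near a ray $\{-iR\mid R\ge R_0\}$. It is compact by \eqref{eq:f}. On the ray $\|\mathsf K\|=O(R^{-2j})$, and
\[
\operatorname{tr}\,(R^{2j}\mathsf K)^N=\pm(2\pi\hbar)^{-l}(I_N+O(\hbar)).
\]
By Lidskii's theorem, $\mathsf K(\tau_0)$ has a nonzero eigenvalue $-1/c$ at some point $\tau_0$ of the ray.

With this $c$, the operator $L(\tau,0)=(1+c\mathsf K(\tau))q^W$ is not invertible at $\tau_0$, but it is invertible far out on the ray. By the analytic Fredholm theorem, $L(\tau,0)^{-1}$ has a pole at $\tau_0$. Take a small circle around $\tau_0$ in $\{\im\tau<0\}$. Then $L(\tau,\eta)$ is invertible for $\tau$ near the circle and small $\eta$. There are an integer $\nu\ge0$ and a Hermite function $\varphi_0(z)$ with $\oint\tau^\nu L(\tau,0)^{-1}\varphi_0\,d\tau\ne0$.

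\emph{Step 3.} Let $\mathcal E$ be the space of smooth functions of $(\tau,\eta)$ with values in $\mathcal S_{z,y'}$ which are holomorphic in $\tau$ near the circle and supported in a small ball in $\eta$. Put
\[
\iota\varphi=\oint\!\int e^{it\tau+iy\eta}\varphi\,d\eta\,d\tau,\qquad E=L(\tau,\eta)^{-1}.
\]
The letters $t,y,D_t,D_y$ act as $i\dif_\tau,i\dif_\eta,\tau,\eta$. Let $F=EF_0$, where $F_0=\tau^\nu\chi(\eta)\varphi_0(z)e^{-|y'|^2}$ and $\chi$ is a Gevrey cut-off with $\chi(0)=1$. Then $L\iota F=\iota F_0=0$. The function $\iota F$ is not identically zero at $t=0$, hence not for $t<0$.

For a letter $X$ we have $[X,E]=-E[X,L]E$. The repeated commutators of $L$ with letters are, up to powers of $i$, the finitely many operators $L_\alpha=(\dif^\alpha(q+cq_1))^W$. The operators $E$ and $L_\alpha E$ are uniformly bounded on $L^2$. Moving all letters to the right, we write $\mathcal WF$ as a sum of at most $C^{b+1}b!$ terms. Each is a product of at most $2b+1$ such bounded operators, applied to a product of at most $b$ letters acting on $F_0$. Since $e^{it\tau}$ decays exponentially as $t\to-\infty$, \eqref{eq:word} follows.
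\end{proof}

\subsection{Proof of Theorem \ref{thm:nec}}

We follow the scheme of \cite{IP} and \cite{Ho}: we rescale the operator and violate an a priori estimate. We may assume $\xi_n(\rho)\ne0$. Take $c$ and $j$ as above, with $j=1$ in Case A, and set
\[
P=\big(p+c\,(\xi_n/\xi_n(\rho))^j\,\dif_{\xi_0}^{2j}p\big)^W .
\]
This is a differential operator with analytic coefficients and principal symbol $p$. It satisfies (IP) by Lemma \ref{lem:der}.

\emph{Step 1: rescaling.} The curve selection lemma \cite{Lo} states that a point in the closure of a semianalytic set is the endpoint of an analytic arc lying in the set. Apply it to the set
\[
\{(X,r,\beta,(a_\alpha)_{|\alpha|\le m})\mid r>0,\ \beta\ne0,\ r^{|\alpha|}\dif^\alpha p(X)=\beta a_\alpha\}
\]
and the point $(\rho,0,0,(\dif^\alpha q(0)))$. Along the resulting arc, with parameter $\vartheta>0$, we have $|\beta|\ge r^m/C$, because $p$ is monic in $\xi_0$. Since $p$ is analytic, the coefficient of $Z^\alpha$ in $p(X+rZ)/\beta-q(Z)$ is therefore at most $\vartheta^{\kappa(1+|\alpha|)}$ in modulus, for some $\kappa>0$, all $\alpha$ and small $\vartheta$.

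Write $X=(\bar x,\bar\xi)$ for the point on the arc. The substitution
\[
(x,\xi)\mapsto\big(\bar x+rx,\ r^{-2}(\bar\xi+r\xi)\big)
\]
is symplectic. It turns the Weyl symbol of $r^{2m}P/\beta$ into $q+c\,\dif_\tau^{2j}q$, plus a power series with coefficient bounds of the same kind. In Case A we also make the symplectic substitution in \eqref{eq:A}, with $\mu$ a sufficiently small power of $1/\vartheta$.

Let $\ep$ be a sufficiently small positive power of $\vartheta$. By Cauchy's inequalities we arrive, in both cases, at affine symplectic coordinates $Z$ with the following properties.
\begin{itemize}
\item $x_0$ is an increasing affine function of the coordinate $t$.
\item $x-\bar x$ and $\xi$ are affine functions of $Z$ with coefficients $O(\ep)$ and $O(\ep^{-C})$ respectively, and $\bar x\to0$.
\item Up to a constant factor $O(\ep^{-C})$, the Weyl symbol of $P$ is that of an unstable operator $L$ plus $\sum r_\alpha Z^\alpha$, where $|r_\alpha|\le\ep^{1+|\alpha|}$.
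\end{itemize}
Let $P^{(N)}$ be obtained by truncating the Taylor series of the Weyl symbol in $x-\bar x$ at degree $N\ge m$. This only deletes some terms of the power series obtained from the first substitution. So the last property holds for $P^{(N)}$ as well, uniformly in $N$, with a finite sum $R=\sum_{|\alpha|\le N+m}r_\alpha(Z^\alpha)^W$.

Let $\mathcal U$ be a metaplectic operator implementing the change of coordinates. It is unitary and transforms Weyl symbols exactly. In particular it turns multiplication by a function of $t$ into multiplication by the corresponding function of $x_0$.

\emph{Step 2: an approximate solution.} Let $N=\lfloor\ep^{-a_0}\rfloor$ with $a_0>0$ small, and put
\[
\varphi=\sum_{\nu<N}(-ER)^\nu F,\qquad\text{so that}\qquad(L+R)\iota\varphi=\iota R(-ER)^{N-1}F .
\]
Each $(Z^\alpha)^W$ is an average of products of $|\alpha|$ letters. Expand the powers of $ER$, and group the terms according to $l=\sum_\nu(1+|\alpha_\nu|)\le N(N+m+1)$. For each $l$ there are at most $C^l$ terms, with coefficients at most $\ep^l$. After applying a further product $\mathcal W$ of $b$ letters, they contribute at most $(\ep N^C)^lC^{b+1}b!^C$, by \eqref{eq:word}. We choose $a_0$ so that $\ep N^C\to0$. In $R(-ER)^{N-1}F$ only $l\ge N$ occurs. Hence, in $L^2(t<1)$,
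\[
\iota\varphi\to\iota F,\qquad\|\mathcal W\iota\varphi\|\le C^{b+1}b!^C,\qquad\|\mathcal W(L+R)\iota\varphi\|\le e^{-N}C^{b+1}b!^C .
\]

Take cut-off functions of class $\gamma^{(2)}$ as follows. The function $\chi_1(t)$ equals $1$ for $t\le0$ and $0$ for $t\ge1/2$. The function $\chi_2(t)$ equals $1$ for $t\le2/3$ and $0$ for $t\ge1$. The function $\chi(x)$ equals $1$ near $0$ and has small support in $\omega_a$. Put
\[
u=\mathcal U(\chi_2\iota\varphi),\qquad f=\chi_1P(\chi u).
\]
Then
\begin{equation}\label{eq:mom}
\|(x-\bar x)^\alpha D^\beta u\|\le\ep^{|\alpha|-C|\beta|}C^{|\alpha|+|\beta|+1}(\alpha!\beta!)^C .
\end{equation}
For $N/2\le|\alpha|\le N$ and small $a_0$, the factors depending on $\alpha$ are at most $e^{-C'N}$, for any given $C'$, when $\ep$ is small. Write
\[
f=\chi_1\chi P^{(N)}u+\chi_1\chi(P-P^{(N)})u+\chi_1[P,\chi]u .
\]
The first term is controlled by the bound for $(L+R)\iota\varphi$. In the second, the coefficients of $P-P^{(N)}$ are uniformly analytic and vanish to order $N-m$ at $\bar x$. In the third, $|x-\bar x|$ is bounded below. So \eqref{eq:mom} yields
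\[
\|D^\beta f\|\le e^{-N}\ep^{-C(|\beta|+1)}|\beta|!^C\qquad\text{for all }\beta .
\]
For $|\beta|\ge N/4$ no gain is needed here, since $e^{-N}$ is absorbed by increasing $C$. Consequently, for large $s$,
\begin{equation}\label{eq:small}
|f|_s:=\sup_\beta\frac{\|D^\beta f\|}{|\beta|!^s}\le\ep^{-C}\exp\big(-N+s\,\ep^{-C/(s-C)}\big)\longrightarrow0 .
\end{equation}
On the other hand, $\|\chi u\|_{L^2(t<0)}\to\|\iota F\|_{L^2(t<0)}>0$.

\emph{Step 3: the contradiction.} Suppose that the Cauchy problem is well posed at the origin in $C^\infty$ or in $\gamma^{(s)}$. Consider the Banach space of functions $f$ supported in $\supp\chi$ with $|f|_s<\infty$. By (i), (ii) and the closed graph theorem, the solution map $f\mapsto u_f$ is continuous from this space into $C^\infty(\omega_a)$.

For our $f$, the function $P(\chi u-u_f)=(1-\chi_1)P(\chi u)$ belongs to $\gamma^{(s)}\cap C_0^\infty(\omega_a)$ and vanishes for $t<0$. By (i) and (ii), $\chi u=u_f$ for $t<0$. Hence $\|\chi u\|_{L^2(t<0)}\le C|f|_s$, which contradicts \eqref{eq:small}. \qed

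\section{Cones and examples}\label{sec:ex}

We first show that the ordinary localizations do not decide the question. In two variables let
\[
p=(\xi_0-x_1^2\xi_1)\big(\xi_0^2-(x_0^2+x_1^4+x_1^6)\xi_1^2\big).
\]
The only multiple characteristics are the triple ones, and they form the manifold $\{x=0,\ \xi_0=0\}$. At $\xi_1=\pm1$ we have $p_\rho=\xi_0(\xi_0^2-x_0^2)$. This is strictly hyperbolic modulo $\Lambda(p_\rho)$. It is transversal, because $\Lambda(p_\rho)\subset\{x_0=0\}$.

Now blow up at $X=(0,a;a^2,1)$ with $r=a^3$, as $a\to0$. Two of the $g_j(X)$ are $O(a^4)$, and the third is about $2a^2$. On balls of radius $O(r)$ the gradients of the roots are $O(a)$. The blow-up is therefore $\xi_0^2$, which is not transversal. By Theorem \ref{thm:nec}, the Cauchy problem is ill posed for some lower order terms satisfying (IP).

We next give a symbol satisfying (T) whose multiple set is singular. In four variables let $p=\det(\xi_0I-S)$, where
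\[
S=\begin{pmatrix}\xi_1&\xi_2&x_0\xi_3\\ \xi_2&-\xi_1&x_3\xi_3\\ x_0\xi_3&x_3\xi_3&0\end{pmatrix}.
\]
Explicitly,
\[
p=\xi_0^3-\big(\xi_1^2+\xi_2^2+(x_0^2+x_3^2)\xi_3^2\big)\xi_0-\big((x_0^2-x_3^2)\xi_1+2x_0x_3\xi_2\big)\xi_3^2 .
\]
The multiple characteristics are given by $S=\xi_0(I-3\nu\nu^T)$, where $\nu$ is a unit vector with $3\nu_3^2=1$. At these points $\xi_3\ne0$. The triple ones form the manifold $\Sigma_3=\{\xi_0=\xi_1=\xi_2=x_0=x_3=0\}$. Transversally to $\Sigma_3$, the double ones form a cone over an analytic curve which spans $\R^5$. Hence the multiple set is not contained in finitely many smooth hypersurfaces.

The symbol $p$ is a homogeneous cubic in the five independent functions $\xi_0,\xi_1,\xi_2,x_0\xi_3,x_3\xi_3$. Consider a triple point over $x=0$ with $\xi_3=1$, and replace $\xi_3$ by $1$ in $S$. By homogeneity, the limit localizations of degree $\ge2$ are $\det(\xi_0I-S)$ and the determinants $q_\nu$ of the compressions of $\xi_0I-S$ to the planes $\nu^\perp$. The first is transversal, because $x_0$ vanishes on its space $\Lambda$.

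The coefficient of $x_0$ in $S$ is the quadratic form $2u_1u_3$, with eigenvalues $0$ and $\pm1$. By interlacing, its compression to a plane is scalar only if it is zero. This happens only for $\nu=\pm e_1$ and $\nu=\pm e_3$, which are excluded. So some combination $l$ of the entries of the compression of $\xi_0I-S$ equals $x_0$ plus a linear form in $\xi_1,\xi_2,x_3$. This $l$ vanishes on $\Lambda(q_\nu)$, and $l^\sharp\in\theta+\Lambda(q_\nu)\subset\Gamma(q_\nu)$. Thus $q_\nu$ is transversal.

By continuity and the compactness of the circle of vectors $\nu$, condition (T) holds for small $x$. Since $d_3$ is comparable to the distance from $\Sigma_3$, Theorem \ref{thm:suff} and the necessary condition of \cite{IP} settle this example completely. The Cauchy problem is $C^\infty$ well posed near the origin if and only if $P_2$ vanishes on $\Sigma_3$ there.

\end{document}
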